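\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}

\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\spar}{\mathrm{sp}}
\newcommand{\nz}{\mathrm{nz}}
\newcommand{\IP}{\mathrm{IP}}

\title{A Nearly Quadratic Lower Bound for Majority\\ on Width 3 Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every width-3 branching program for the majority of $n$ bits has length $\Omega(n^2/\log n)$. The program may read each bit any number of times and need not be oblivious. The best bound known before was $\Omega(n\log n)$, due to Alon and Maass (1988) and to Babai, Pudl\'ak, R\"odl, and Szemer\'edi (1990). We also obtain nearly quadratic bounds for approximate majority and for counting modulo a prime $p\ge5$, and a nearly quadratic separation between widths 3 and 4.

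The proof carries the bottleneck decomposition of Steinke, Vadhan, and Wan (2014) from read-once programs to unrestricted ones. It yields a bound on Fourier sparsity over $\F_3$. If $f$ has a width-3 program of length $s$, then, after some variables are fixed and for suitable $x$ and $h$, the derivative $f(y)\oplus f(y\oplus h)$ is constant on a set containing $x$ whose indicator function has only
$$2^{O(|h|\cdot (s/n)\cdot\log n)}$$
nonzero Fourier coefficients.
\end{abstract}

\section{Introduction}

\subsection{Lower Bounds for Bounded-Width Computation}

A long-standing problem about computation with little memory is to determine how long a branching program of constant width must be to compute the majority of $n$ bits. A program of width $w$ and length $s$ passes through $s$ layers while holding one of $w$ states. In each layer it looks at one input bit, whose position may depend on the current state, and uses that bit to choose its next state. The same bit may be read in any number of layers. The state after the last layer decides whether the input is accepted.

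The problem goes back to Borodin, Dolev, Fich, and Paul \cite{BDFP}. They proved a bound of $\Omega(n^2/\log n)$ for width 2 and conjectured that polynomial length does not suffice for any constant width. Yao \cite{Yao} confirmed the conjecture for width 2, and Barrington \cite{Bar89} refuted it for width 5 and above. For widths 3 and 4, the only available lower bounds have been those that hold for every constant width. The first superlinear bound is due to Chandra, Furst, and Lipton \cite{CFL}. Following Ajtai et al.~\cite{Ajtai}, the bound $\Omega(n\log n)$ was reached by Alon and Maass \cite{AM} and by Babai, Pudl\'ak, R\"odl, and Szemer\'edi \cite{BPRS}. Lecomte, Ramakrishnan, and Tan \cite{LRT} later gave a different proof of it. To our knowledge it has not been improved for any width above 2.

Stronger bounds for width 3 have required a different function or a weaker model. Ne\v{c}iporuk's method \cite{Nec} gives $\Omega(n^2/\log n)$ for functions with many subfunctions. This is the best bound we know of for any function in $\mathrm{P}$, but the method gives nothing superlinear for symmetric functions. Superpolynomial bounds hold for a function in nondeterministic quasipolynomial time, because polynomial-length programs of width 3 lie in $\mathrm{ACC}^0$ \cite{BT,MW}. Barrington \cite{Bar85} proved exponential bounds for width-3 \emph{permutation} programs, in which no layer ever merges two states.

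Programs that mix permutation layers with merging layers are much better understood when they are read-once. Steinke, Vadhan, and Wan \cite{SVW} bounded the Fourier growth of such programs and built a pseudorandom generator for them. Their key idea is that a random restriction turns merging layers into \emph{bottlenecks} of width 2, so that the program becomes a width-2 computation on simple chunks. We show that this idea also gives lower bounds when the input is read many times.

\begin{theorem}[Main Result]\label{thm:main}
Every width-3 branching program that computes the majority of $n$ bits has length $\Omega(n^2/\log n)$. More generally, fix $0<\alpha<1/2$. The bound holds for every function that is $0$ on all inputs with at most $\alpha n$ ones and $1$ on all inputs with at most $\alpha n$ zeros.
\end{theorem}

Thus at width 3 the bound for majority reaches the order of Ne\v{c}iporuk's bound. The theorem does not settle the superpolynomial conjecture, and it says nothing about width 4. The same method gives two further results.

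\begin{theorem}\label{thm:mod}
Fix a prime $p\ge5$. Every width-3 branching program that decides whether the number of ones among $n$ bits is divisible by $p$ has length $\Omega(n^2/\log^2 n)$.
\end{theorem}

Write $\IP(x)=x_1x_2\oplus\cdots\oplus x_{2m-1}x_{2m}$ for the inner product function.

\begin{theorem}\label{thm:sep}
The function $\IP(x)\wedge\IP(z)$ on $n=4m$ bits has a width-4 program of length $O(n)$. Its shortest width-3 program has length between $\Omega(n^2/\log^2n)$ and $O(n^2)$.
\end{theorem}

We know of no earlier polynomial separation between these two widths.

\subsection{Fourier Sparsity of Derivatives}

Every function from $\zo^n$ to $\F_3$ is a unique linear combination of the characters $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$. Define the \emph{cost} of a nonempty set $\Omega\subseteq\zo^n$ to be $\log_2$ of the number of characters that occur in its indicator function. A subcube of codimension $c$ has cost $c$, while the set of inputs of weight divisible by 3 has cost $O(\log n)$. Every set of cost $c$ contains a point of weight at most $c$.

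Sparse representations of this kind are a standard tool against programs over groups and circuits with modular gates \cite{Bar85,BST,KP,CGPT}. The set accepted by a width-3 permutation program of length $s$ has cost $O(\log s)$, which is why such programs need exponential length for majority. For general width-3 programs this fails badly. The function $\IP$ has a width-3 program of length $O(n)$, yet it is not constant on any set of cost below $n/2$.

The derivatives of $\IP$, however, are affine functions. Here the \emph{derivative} of $f$ in direction $h$ is $D_hf(y)=f(y)\oplus f(y\oplus h)$. Our main technical result is that every short width-3 program has derivatives that are easy to certify.

\begin{theorem}[Derivatives of Width 3]\label{thm:structure}
For every $0<\delta<1$ there is a constant $C$ with the following property. Let $n\ge2$, and let $f:\zo^n\to\zo$ be computed by a width-3 program of length $s$, where $n\le s\le n^2$. Then there are a restriction $f'$ of $f$, obtained by fixing at most $\delta n$ variables, and a nonempty set $\Omega_0$ of inputs to $f'$ such that:
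\begin{enumerate}
\item $\cost(\Omega_0)\le C\log n$.
\item Whenever $h\ne0$ and $x,\,x\oplus h\in\Omega_0$, the function $D_hf'$ is constant on some set $\Omega\ni x$ with
$$\cost(\Omega)\le C\cdot|h|\cdot\frac sn\cdot\log n.$$
\end{enumerate}
\end{theorem}

A derivative of majority in a direction of small weight is nonzero only near the middle of the cube. So a set on which it equals $1$ has no point of small weight and must have cost $\Omega(n)$. This is how Theorem \ref{thm:main} follows.

\subsection{Techniques}

Two extreme cases suggest the proof. If no layer ever merges states, the whole program has a sparse representation over $\F_3$. If every layer merges states, the program has width 2. A width-2 computation forgets everything before its last reset, and afterwards only accumulates a parity \cite{BDFP}. In a derivative of that parity, all terms cancel except the few that read a flipped variable.

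We combine these cases in the two steps used in \cite{SVW}. The first is a random restriction. As in Brody and Verbin \cite{BV} and Steinberger \cite{Stein}, a layer that can merge states does so with constant probability when its variables are fixed at random. In \cite{SVW} this cuts the program, at bottlenecks of width 2, into chunks with few non-regular layers. In our setting it ensures that the action of each chunk on a given input can be certified at cost $O(\log n)$.

The second step treats the chunks as the layers of a width-2 program. In \cite{SVW} a chunk either mixes well, or mixes poorly and is built from parities. (Meka, Reingold, and Tal \cite{MRT} develop the view of read-once width-3 programs as parities of short programs.) We use a pointwise form of this dichotomy. On a given input, a chunk either merges the two states of the bottleneck before it, or maps them bijectively onto the states of the next one. We find the last chunk that can merge on any input, and let $\Omega_0$ be a set on which it does. All later chunks contribute to a parity.

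The number of later chunks may be far too large to certify them all, so we take a derivative. As in Ne\v{c}iporuk's method, we cut the program at the layers that read a few chosen variables. There are only $O(|h|s/n)$ such layers, and the derivative depends only on the chunks next to them.

\subsection{Organization}

Section \ref{sec:prelim} defines the model and proves the basic facts about cost. Section \ref{sec:structure} proves Theorem \ref{thm:structure}. Section \ref{sec:bounds} derives Theorems \ref{thm:main}, \ref{thm:mod}, and \ref{thm:sep}, and Section \ref{sec:further} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

We identify subsets of $[n]$ with vectors in $\F_2^n$, and from now on write $x+h$ for $x\oplus h$. The weight of $x$ is $|x|$. The notation $\log$ refers to base 2.

\subsection{Branching Programs}

A \textbf{width-3 program} $B$ of length $s$ has state set $\F_3$, a start state, a set of accept states, and \textbf{layers} $B_1,\dots,B_s$. In each layer, every state either has a single successor, or is labelled by a variable and has two distinct successors, one for each value of that variable. A layer \textbf{reads} the variables that label its states, so it reads at most three.

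On input $x$, layer $t$ is a map $B_t[x]:\F_3\to\F_3$. We write $B_{a\cdots b}[x]$ for the map that applies layers $a,a+1,\dots,b$ in this order; it is the identity if $a>b$. The program \textbf{accepts} $x$ if $B_{1\cdots s}[x]$ takes the start state to an accept state. Fixing some variables gives a program of the same kind on the remaining variables.

Layer $t$ \textbf{collides} on $x$ if $B_t[x]$ is not injective. At most two states are then reachable after it, and we think of it as a bottleneck. An interval $[a,b]$ of layers is a \textbf{chunk for $x$} if no layer $t$ with $a<t<b$ collides on $x$.

\begin{lemma}\label{lem:two}
At most two assignments to the variables read by a layer make that layer a permutation.
\end{lemma}
\begin{proof}
Different assignments give different maps. Suppose three of them give permutations. Two of these, $\pi$ and $\pi'$, have the same sign, so they differ by a 3-cycle and disagree at every state. Each state has at most two successors, so at each state the third permutation agrees with $\pi$ or with $\pi'$. It therefore agrees with one of them at two states, and so equals it. This is a contradiction.
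\end{proof}

For $0\le t\le s$, the \textbf{acceptance function} $A_t[x]:\F_3\to\F_2$ is $1$ on the states from which layers $t+1,\dots,s$ lead to an accept state on input $x$. Thus $A_s$ does not depend on $x$, and
$$A_{a-1}[x]=A_b[x]\circ B_{a\cdots b}[x].$$
The following observation is how we use bottlenecks.

\begin{lemma}\label{lem:bottleneck}
Let $\phi:\F_3\to\F_3$ be non-injective and let $A,A':\F_3\to\F_2$. If $A\circ\phi$ and $A'\circ\phi$ are both nonconstant, then their sum is constant.
\end{lemma}
\begin{proof}
The image of $\phi$ has exactly two points, and both $A$ and $A'$ map it bijectively onto $\F_2$.
\end{proof}

A program is in \textbf{normal form} if its first layer is a constant map, its last layer reads no variable and has image $\{0,1\}$, and its only accept state is $1$. A program for a nonconstant function can be put in normal form by adding two layers. Fixing variables preserves normal form.

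\subsection{Fourier Sparsity}

Let $K$ be a field of characteristic 3. Every function $r:\zo^n\to K$ has a unique expansion $r=\sum_S\widehat r(S)\chi_S$. Its \textbf{sparsity} $\spar(r)$ is the number of nonzero coefficients. For a nonempty set $\Omega\subseteq\zo^n$, define
$$\cost(\Omega)=\log\spar(1_\Omega).$$
Sparsity is submultiplicative, is unchanged by shifts, and does not increase when variables are fixed. In particular,
$$\cost(\Omega\cap\Omega')\le\cost(\Omega)+\cost(\Omega')\qquad\text{and}\qquad\cost(\Omega+h)=\cost(\Omega)$$
whenever these sets are nonempty. The set on which a given character takes a given value has cost at most 1. So a subcube of codimension $c$ has cost at most $c$.

Sets of low cost cannot have isolated points, in the following strong sense.

\begin{lemma}\label{lem:step}
Let $x\in\Omega$ and let $\mathcal F\subseteq\zo^n$ satisfy $|\mathcal F|>2^{\cost(\Omega)}$. Then $x+y+y'\in\Omega$ for some distinct $y,y'\in\mathcal F$. Consequently, $\Omega$ contains a point of weight at most $\cost(\Omega)$.
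\end{lemma}
\begin{proof}
Consider the matrix $R(y,y')=1_\Omega(x+y+y')$ over $\F_3$, indexed by $\mathcal F\times\mathcal F$. Each character of $1_\Omega$ contributes a matrix of rank one, so $R$ has rank less than $|\mathcal F|$. Its diagonal entries are $1$, so it has a nonzero entry off the diagonal.

For the second claim, take $x\in\Omega$ of least weight and let $\mathcal F$ consist of all subsets of $x$. If $|x|>\cost(\Omega)$, the first claim gives a point of $\Omega$ of smaller weight.
\end{proof}

\section{Derivatives of Width-3 Branching Programs}\label{sec:structure}

We now prove Theorem \ref{thm:structure}. The argument has two parts, linked by the following notion.

\begin{definition}
A program $B$ is \textbf{$(k,\gamma)$-tame} if:
\begin{enumerate}
\item Each variable is read by at most $k$ layers.
\item For every input $x$ and every chunk $[a,b]$ for $x$, there is a set $\Omega\ni x$ of cost at most $\gamma$ such that $B_{a\cdots b}[y]=B_{a\cdots b}[x]$ for all $y\in\Omega$.
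\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:part1}
Let $B$ be a width-3 program of length $s\ge2$ on $n$ variables, and let $0<\delta<1$. By fixing at most $\delta n$ variables we can make $B$ $(k,\gamma)$-tame, where $k=6s/(\delta n)$ and $\gamma=O(\delta^{-2}\log s)$.
\end{proposition}

\begin{proposition}\label{prop:part2}
Let $f$ be computed by a $(k,\gamma)$-tame program in normal form. There is a nonempty set $\Omega_0$ of cost at most $\gamma$ with the following property. Whenever $x,x+h\in\Omega_0$, the function $D_hf$ is constant on some set $\Omega\ni x$ of cost at most $(2\gamma+3)k|h|+4\gamma$.
\end{proposition}

These two propositions give the theorem at once.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
If $f$ is constant, take both sets to be the whole cube. Otherwise put the program in normal form and apply Proposition \ref{prop:part1}. Since $n\le s\le n^2$, we get $k=O(s/n)$ and $\gamma=O(\log n)$, with constants depending on $\delta$. Apply Proposition \ref{prop:part2} to the restricted program. The term $4\gamma$ is absorbed because $|h|s/n\ge1$.
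\end{proof}

\subsection{Part 1 -- Bottlenecks from a Random Restriction}

For an interval $I$ of layers, let $P_I$ be the set of inputs on which no layer of $I$ collides. We first show that, after a restriction, every $P_I$ depends on few variables. The reason is that an interval with many independent chances to collide will be forced to do so.

\begin{lemma}\label{lem:restrict}
Let $\ell=96\,\delta^{-2}\ln(3s^2)$. We can fix at most $\delta n/2$ variables so that, in the restricted program, membership in each $P_I$ depends on at most $\ell$ variables.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:two}, a layer avoids collision exactly when the variables it reads take one of at most two assignments. A set of one or two assignments is defined by equations of the forms $x_i=c$ and $x_i+x_j=c$. Hence every nonempty $P_I$ is defined by such equations.

Consider a nonempty $P_I$. Call a variable \emph{frozen} if it is constant on $P_I$. Divide the other variables into classes, putting $x_i$ and $x_j$ together if $x_i+x_j$ is constant on $P_I$. The defining equations involve only frozen variables and variables in classes of size at least 2. Call $I$ \emph{large} if there are more than $\ell$ such variables.

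Each frozen variable gives one equation that holds throughout $P_I$. A class of size $q\ge2$ gives $\lfloor q/2\rfloor\ge q/3$ such equations on disjoint pairs. So for a large $I$ there are at least $\ell/3$ equations that hold throughout $P_I$, involve at most two variables each, and share no variables.

Now fix each variable independently with probability $\delta/4$, to a uniformly random value. Each of these equations has all its variables fixed and is violated with probability at least $\delta^2/32$, independently of the others. If that happens, $P_I$ is empty in the restricted program. So a large $I$ keeps $P_I$ nonempty with probability at most
$$\exp(-\delta^2\ell/96)=\frac1{3s^2}.$$
There are at most $s^2$ nonempty intervals. By Markov's inequality, more than $\delta n/2$ variables are fixed with probability at most $1/2$. Since $1/3+1/2<1$, some outcome fixes at most $\delta n/2$ variables and makes $P_I$ empty for every large $I$. Every other $P_I$ already depended on at most $\ell$ variables.
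\end{proof}

Once these few variables are known, the inside of a chunk is a permutation program. We can then use the sparse representation of such programs \cite{Bar85,BST}.

\begin{lemma}\label{lem:chunk}
Suppose that each $P_I$ depends on at most $\ell$ variables. If $[a,b]$ is a chunk for $x$, then $B_{a\cdots b}[y]=B_{a\cdots b}[x]$ for all $y$ in some set that contains $x$ and has cost at most $\ell+2\log s+11$.
\end{lemma}
\begin{proof}
Let $J=[a+1,b-1]$, so that $x\in P_J$. Let $Q$ be the subcube of inputs that agree with $x$ on the variables on which $P_J$ depends and on the variables read by layers $a$ and $b$. Then $Q\subseteq P_J$ and $\cost(Q)\le\ell+6$. Layers $a$ and $b$ act in the same way on all of $Q$.

Each layer $t\in J$ is a permutation throughout $Q$. By Lemma \ref{lem:two} it reads at most one variable that is free in $Q$. Every permutation of $\F_3$ is affine, so for $y\in Q$ we can write
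$$B_t[y](u)=\sigma_t(y)\,u+\tau_t(y),$$
where $\sigma_t$ is $\pm1$ times a character and $\spar(\tau_t)\le2$. Composing these maps gives $B_{a+1\cdots b-1}[y](u)=\sigma(y)u+\tau(y)$, where
$$\sigma=\prod_{t\in J}\sigma_t\qquad\text{and}\qquad\tau=\sum_{t\in J}\tau_t\prod_{t'\in J,\ t'>t}\sigma_{t'}.$$
Thus $\sigma$ is $\pm1$ times a character and $\spar(\tau)\le2s$.

The set $\{y:\sigma(y)=\sigma(x)\}$ has cost at most 1. The set $\{y:\tau(y)=\tau(x)\}$ has indicator $1-(\tau(y)-\tau(x))^2$, of sparsity at most $1+(2s+1)^2\le16s^2$. Intersect these two sets with $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:part1}]
Fix the variables given by Lemma \ref{lem:restrict}. Each layer reads at most three variables, so at most $\delta n/2$ variables are read by more than $6s/(\delta n)$ layers. Fix those that are still free arbitrarily. Each $P_I$ still depends on at most $\ell$ variables, so Lemma \ref{lem:chunk} applies.
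\end{proof}

\subsection{Part 2 -- The Width-2 Computation on Chunks}

Throughout this section, $B$ is a $(k,\gamma)$-tame program in normal form, of length $s$, that computes $f$. We split $B$ at a layer $b$. The part up to $b$ can be made to forget its input, and the part after $b$ never forgets.

\begin{lemma}\label{lem:reset}
There are a layer $b$, a state $v$, and a nonempty set $\Omega_0$ of cost at most $\gamma$ such that:
\begin{enumerate}
\item $f(y)=A_b[y](v)$ for all $y\in\Omega_0$.
\item $A_t[y]$ is nonconstant for every input $y$ and every $t\ge b$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:parity}
Suppose that $A_t[y]$ is nonconstant for every input $y$ and every $t\ge b$. Let $v$ be a state and let $g(y)=A_b[y](v)$. For all $x$ and $h$, the function $D_hg$ is constant on some set $\Omega_1\ni x$ of cost at most $(2\gamma+3)k|h|+2\gamma$.
\end{lemma}

We first deduce the proposition from these lemmas.

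\begin{proof}[Proof of Proposition \ref{prop:part2}]
Take $b$, $v$, and $\Omega_0$ from Lemma \ref{lem:reset}. Given $x,x+h\in\Omega_0$, take $\Omega_1$ from Lemma \ref{lem:parity} and set
$$\Omega=\Omega_0\cap(\Omega_0+h)\cap\Omega_1.$$
This set contains $x$ and has cost at most $(2\gamma+3)k|h|+4\gamma$. If $y\in\Omega$, then $y$ and $y+h$ both lie in $\Omega_0$. Hence $D_hf(y)=D_hg(y)$, which is constant on $\Omega$.
\end{proof}

\subsubsection*{The Last Chunk That Can Reset}

\begin{proof}[Proof of Lemma \ref{lem:reset}]
Let $a$ be the largest index such that $A_{a-1}[x]$ is constant for some input $x$, and fix such an $x$. The index exists because the first layer is a constant map. Also $a\le s-1$, because $A_{s-1}$ and $A_s$ are nonconstant. By the choice of $a$, the function $A_t[y]$ is nonconstant for all $y$ and all $t\ge a$.

Let $b$ be the first layer after $a$ that collides on $x$. It exists because the last layer always collides. The map $B_{a+1\cdots b}[x]$ is not injective, and
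$$A_a[x]=A_b[x]\circ B_{a+1\cdots b}[x]$$
is nonconstant. So the image of $B_{a+1\cdots b}[x]$ has exactly two points, and $A_b[x]$ distinguishes them.

The image of $B_{a\cdots b}[x]$ lies within these two points, and $A_{a-1}[x]=A_b[x]\circ B_{a\cdots b}[x]$ is constant. Therefore $B_{a\cdots b}[x]$ is a constant map. Let $v$ be its value.

The interval $[a,b]$ is a chunk for $x$. By tameness there is a set $\Omega_0\ni x$ of cost at most $\gamma$ on which $B_{a\cdots b}$ is this same constant map. On every input in $\Omega_0$ the program is in state $v$ after layer $b$, which gives the first claim. The second holds because $b>a$.
\end{proof}

\subsubsection*{The Chunks That Never Reset}

\begin{proof}[Proof of Lemma \ref{lem:parity}]
Call a layer \emph{touched} if it reads a variable in $h$. Divide the layers $b+1,\dots,s$ into \emph{pieces}, each of which is a single touched layer or a maximal interval of untouched layers. There are at most $k|h|$ pieces of the first kind and at most $k|h|+1$ of the second.

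We define $\Omega_1$ by imposing conditions on $y$ for each piece.
\begin{itemize}
\item[(a)] For a touched layer, require $y$ to agree with $x$ on the variables it reads. This costs at most 3.
\item[(b)] Let $[a,e]$ be an untouched piece in which no layer collides on $x$. It is a chunk for $x$. Use tameness to ensure that $B_{a\cdots e}[y]=B_{a\cdots e}[x]$. This costs at most $\gamma$.
\item[(c)] Let $[a,e]$ be any other untouched piece, and let $t_1\le t_2$ be its first and last layers that collide on $x$. Both $[a,t_1]$ and $[t_2,e]$ are chunks for $x$. Use tameness to ensure that
$$B_{a\cdots t_1}[y]=B_{a\cdots t_1}[x]\qquad\text{and}\qquad B_{t_2\cdots e}[y]=B_{t_2\cdots e}[x].$$
This costs at most $2\gamma$. We impose nothing further on the layers between $t_1$ and $t_2$.
\end{itemize}
Then $x\in\Omega_1$, and $\cost(\Omega_1)\le3k|h|+2\gamma(k|h|+1)$, as claimed.

Fix $y\in\Omega_1$. Say that position $t$ is \emph{matched} if there is a single constant $c\in\F_2$ with
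$$A_t[y]=A_t[x]+c\qquad\text{and}\qquad A_t[y+h]=A_t[x+h]+c.$$
Position $s$ is matched, with $c=0$. We show for each piece $[a,e]$ that if $e$ is matched then so is $a-1$.

In cases (a) and (b), the piece acts in the same way on $y$ as on $x$, and in the same way on $y+h$ as on $x+h$. So $a-1$ is matched with the same constant as $e$.

In case (c), each layer of the piece acts identically on $x$ and $x+h$, and identically on $y$ and $y+h$. Hence $B_{t_2\cdots e}$ is the same non-injective map on all four inputs, and position $t_2-1$ is matched. The functions $A_{t_2-1}[x]$ and $A_{t_2-1}[x+h]$ are nonconstant, and both factor through this map. By Lemma \ref{lem:bottleneck}, their sum is a constant $d$. Since $t_2-1$ is matched, $A_{t_2-1}[y]+A_{t_2-1}[y+h]$ is the same constant.

Now compose the first sum with $B_{a\cdots t_2-1}[x]=B_{a\cdots t_2-1}[x+h]$, and the second with $B_{a\cdots t_2-1}[y]=B_{a\cdots t_2-1}[y+h]$. These two maps may differ, but the sums are constant, so
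\begin{equation}\label{eq:d}
A_{a-1}[x]+A_{a-1}[x+h]=d=A_{a-1}[y]+A_{a-1}[y+h].
\end{equation}
Finally, $A_{a-1}[x]$ and $A_{a-1}[y]$ are nonconstant, and both factor through the non-injective map $B_{a\cdots t_1}[x]=B_{a\cdots t_1}[y]$. By Lemma \ref{lem:bottleneck} they differ by a constant $c'$. By \eqref{eq:d}, $A_{a-1}[x+h]$ and $A_{a-1}[y+h]$ also differ by $c'$. So $a-1$ is matched.

Working backwards through the pieces, we conclude that position $b$ is matched. Evaluating at $v$ and adding the two equations gives $g(y)+g(y+h)=g(x)+g(x+h)$.
\end{proof}

\section{The Lower Bounds}\label{sec:bounds}

In each lower bound proof we take $n$ to be large. We may assume that the length $s$ is at most $n^2$, and we may pad with identity layers so that $s\ge n$. Theorem \ref{thm:structure} then applies.

\subsection{Majority}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ satisfy the general hypothesis; majority does so with $\alpha=1/3$. Apply Theorem \ref{thm:structure} with $\delta=\alpha/2$, and put $\beta=\alpha n/2$. The restricted function $f'$ is $0$ on inputs with at most $\beta$ ones and $1$ on inputs with at most $\beta$ zeros.

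We first find two nearby points of $\Omega_0$ on which $f'$ differs. By Lemma \ref{lem:step}, $\Omega_0$ contains a point of weight at most $C\log n\le\beta$, and $f'$ is $0$ there. Choose $x\in\Omega_0$ of largest weight subject to $f'(x)=0$. Then $x$ has more than $\beta$ zeros.

Let $c=\lceil C\rceil+1$, and let $\mathcal F$ consist of the $c$-element subsets of the zero coordinates of $x$. For large $n$,
$$|\mathcal F|\ge(\beta/c)^c>n^C\ge2^{\cost(\Omega_0)}.$$
Lemma \ref{lem:step} gives a nonempty set $h$ of at most $2c$ zero coordinates of $x$ with $x+h\in\Omega_0$. The point $x+h$ is heavier than $x$, so $f'(x+h)=1$. Thus $D_hf'(x)=1$.

Theorem \ref{thm:structure} now gives a nonempty set $\Omega$ of cost at most $2cC(s/n)\log n$ on which $D_hf'=1$. By Lemma \ref{lem:step}, some $y\in\Omega$ has weight at most $\cost(\Omega)$. One of $y$ and $y+h$ is accepted and so has weight greater than $\beta$. Therefore
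$$2cC\cdot\frac sn\cdot\log n+2c>\frac{\alpha n}2,$$
which gives $s=\Omega(n^2/\log n)$.
\end{proof}

\subsection{Counting Modulo a Prime}

The remaining two bounds use an uncertainty principle, of the kind found in \cite{BST,CGPT}. We include its short proof. Write $\nz(v)$ for the number of nonzero entries of a vector $v$.

\begin{lemma}\label{lem:uncertainty}
Let $M$ be an invertible $2\times2$ matrix over a field, with no zero entry. Every nonzero vector $v$ of length $2^m$ satisfies $\nz(v)\cdot\nz(M^{\otimes m}v)\ge2^m$.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Split $v$ into halves $v_0,v_1$ and put $w_i=M^{\otimes(m-1)}v_i$. The vector $M^{\otimes m}v$ is obtained by applying $M$ to each pair of corresponding entries of $w_0$ and $w_1$.

Suppose one half of $v$ is zero, and let $v_i$ be the other. Since $M$ has no zero entry, $\nz(M^{\otimes m}v)=2\,\nz(w_i)\ge2^m/\nz(v)$. If both halves are nonzero, choose $i$ with $\nz(v_i)\le\nz(v)/2$. Since $M$ is invertible, $\nz(M^{\otimes m}v)\ge\nz(w_i)\ge2^{m-1}/\nz(v_i)\ge2^m/\nz(v)$.
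\end{proof}

\begin{lemma}\label{lem:modstep}
Let $p\ge5$ be prime, let $x\in\Omega$, and let $c=\cost(\Omega)$.
\begin{enumerate}
\item If $|U|>2c$, some $h\subseteq U$ satisfies $x+h\in\Omega$ and $|x+h|\not\equiv|x|\pmod p$.
\item If $|W|\ge2^pc+p$, the points $x+h\in\Omega$ with $h\subseteq W$ have weights in every residue class modulo $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, let $r$ be the restriction of $1_\Omega$ to the subcube through $x$ with free coordinates $U$. Let $\zeta$ be a primitive $p$-th root of unity in an extension of $\F_3$, and put $\psi(y)=\prod_{i\in U}\zeta^{y_i}$. We have
$$\zeta^{y_i}=\lambda+\mu\,\chi_{\{i\}}(y),\qquad\text{where }\lambda=\frac{1+\zeta}2\text{ and }\mu=\frac{1-\zeta}2.$$
So multiplication by $\psi$ acts on Fourier coefficients as the $|U|$-th tensor power of $\left(\begin{smallmatrix}\lambda&\mu\\ \mu&\lambda\end{smallmatrix}\right)$. This matrix has nonzero entries and determinant $\zeta$. If no suitable $h$ exists, then $r\psi$ is a nonzero scalar multiple of $r$. Lemma \ref{lem:uncertainty} then gives $2^{2c}\ge\spar(r)^2\ge2^{|U|}$, a contradiction.

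For the second part, choose disjoint sets $U_1,\dots,U_{p-1}\subseteq W$ with $|U_j|=\lfloor2^jc\rfloor+1$, and put $\Gamma_1=\Omega$. Suppose $\Gamma_j$ contains $x$ and has cost at most $2^{j-1}c$. Take $h_j\subseteq U_j$ by applying the first part to $\Gamma_j$, and set $\Gamma_{j+1}=\Gamma_j\cap(\Gamma_j+h_j)$. This set contains $x$ and has cost at most $2^jc$.

Since $x\in\Gamma_p$, we have $x+\sum_{j\in J}h_j\in\Omega$ for every $J\subseteq[p-1]$. The $h_j$ are disjoint, so their effects on the weight add, and each effect is nonzero modulo $p$. The subset sums of $p-1$ nonzero residues cover all residues, because each new residue enlarges the set of sums until that set is everything.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mod}]
Apply Theorem \ref{thm:structure} with $\delta=1/2$. For some residue $a$, the function $f'$ tests whether $|y|\equiv a\pmod p$. Take any $x\in\Omega_0$. The first part of Lemma \ref{lem:modstep} gives $h$ with $|h|=O(\log n)$, $x+h\in\Omega_0$, and $d=|x+h|-|x|\not\equiv0\pmod p$. Hence $D_hf'$ is constant on a set $\Omega\ni x$ of cost $O((s/n)\log^2n)$.

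If $y$ agrees with $x$ on $h$, then $D_hf'(y)=1$ exactly when $|y|$ is congruent to $a$ or $a-d$. So the points of $\Omega$ that agree with $x$ on $h$ miss some residue class. Apply the second part of Lemma \ref{lem:modstep} to the free coordinates outside $h$. It gives $2^p\cost(\Omega)+p>n/2-|h|$, and so $s=\Omega(n^2/\log^2n)$.
\end{proof}

\subsection{Width 3 Versus Width 4}

\begin{lemma}\label{lem:ipstep}
Let $x\in\Omega$, and let $U$ be a union of $q>\cost(\Omega)$ disjoint pairs of coordinates. Let $Q(y)$ be the sum modulo 2 of $y_iy_j$ over these pairs $\{i,j\}$. Then some $h\subseteq U$ satisfies $x+h\in\Omega$ and $Q(x+h)\ne Q(x)$.
\end{lemma}
\begin{proof}
Let $r$ be the restriction of $1_\Omega$ to the subcube through $x$ with free coordinates $U$, and put $\psi=(-1)^Q$. Then $\widehat\psi(S)=2^{-q}(-1)^{Q(S)}$ for $S\subseteq U$. Write $T^*$ for the set obtained from $T$ by swapping the two coordinates of every pair. We have
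$$\widehat{r\psi}(T)=\sum_S\widehat r(S)\,\widehat\psi(S+T)=2^{-q}(-1)^{Q(T)}\sum_S(-1)^{|S\cap T^*|}\,(-1)^{Q(S)}\,\widehat r(S).$$
Up to signs, a nonzero scalar, and a permutation of the entries, this map is the $2q$-th tensor power of $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. If no suitable $h$ exists, then $r\psi=\pm r$. Lemma \ref{lem:uncertainty} gives $\spar(r)^2\ge2^{2q}$, contradicting $q>\cost(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
We begin with the upper bounds. A width-3 program can add $c\chi_S(x)$ to its state in $2|S|+1$ layers: multiply the state by $\chi_{\{i\}}(x)$ for each $i\in S$, add $c$, and repeat the multiplications. So it can add the value of a monomial of degree at most 4 in $O(1)$ layers. If the state was in $\{0,1\}$ and we then send $2$ to $0$, the effect is to add that monomial modulo 2.

The function $\IP(x)\wedge\IP(z)$ is a sum modulo 2 of $m^2$ monomials of degree 4, so it has a width-3 program of length $O(n^2)$. In width 4 we first compute $\IP(x)$ on three states. If the result is $0$, we move to a fourth, rejecting state and stay there. Otherwise we go on to compute $\IP(z)$. The length is $O(n)$.

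For the lower bound, apply Theorem \ref{thm:structure} with $\delta=1/8$. At most $m/2$ variables are fixed, so each inner product keeps at least $m/2$ pairs entirely free. Take any $y\in\Omega_0$. By Lemma \ref{lem:ipstep}, there is a set $h$ of $O(\log n)$ free variables of the first inner product such that $y+h\in\Omega_0$ and adding $h$ to $y$ flips that inner product. Hence $D_hf'$ is constant on a set $\Omega\ni y$ of cost $O((s/n)\log^2n)$.

On points that agree with $y$ in the variables of the first inner product, $D_hf'$ equals the second inner product. If $\cost(\Omega)<m/2$, Lemma \ref{lem:ipstep} gives such a point in $\Omega$ at which the second inner product differs from its value at $y$. This is impossible. So $\cost(\Omega)\ge m/2$, and $s=\Omega(n^2/\log^2n)$.
\end{proof}

\section{Further Work}\label{sec:further}

Our method stops at quadratic length, since no set has cost greater than $n$. Theorem \ref{thm:sep} shows that it gives the right answer, up to logarithmic factors, for at least one function. For majority we expect the truth to be much larger. The construction in the proof of Theorem \ref{thm:sep} shows that width-3 programs simulate, with polynomial overhead, a parity of $\mathrm{MOD}_3$ gates whose inputs are parities. A superpolynomial bound would therefore have to apply to those circuits too. A nearer goal is to remove the factor $\log n$ from Theorem \ref{thm:main}, which would take width 3 past Ne\v{c}iporuk's bound.

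Two things change at width 4. A collision can leave three states, so Lemma \ref{lem:bottleneck} no longer applies. Also, the permutations of four states are not affine maps over $\F_3$, and we have no substitute for Lemma \ref{lem:chunk}. It remains open to prove a bound of $\omega(n\log n)$ for majority at width 4.

Finally, our proof finds a few inputs on which a short program must err. It would be interesting to show that such a program errs on a constant fraction of inputs. One route would be to extend the Fourier growth bounds of \cite{SVW} to programs that read each bit $n^{\Omega(1)}$ times.

\end{document}
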